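# Exponential Delay under the Longest-in-System Schedule in Packet Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** A packet network needs a local rule for deciding which packet crosses a link next. A natural rule is Longest-in-System (LIS), which sends the packet that entered the network first. LIS is stable on every network at every injection rate $r<1$, and its delay is linear in the network size on acyclic networks. For general networks, the known upper bound is exponential, and the question of a polynomial bound dates from 1996. This paper answers it in the negative. For every $r\in(0,1)$, we construct networks of bounded degree with $m$ edges on which LIS has delay and queue size $2^{\Omega(m)}$. On $n\ge 44/r$ nodes, with burst size two, the worst-case delay lies between $(4/r)(1-r)^{-n/132}$ and $(2/r)(1-r)^{-n}$. The known upper bound is therefore tight up to a constant factor in the exponent, uniformly in the rate. The crossing times in the construction resemble the uniformly dominating vectors that Li, Boyaci and Xia introduced for longest-queue-first scheduling.

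**Keywords:** Adversarial Queueing, Longest-in-System Policy, Packet Delay, Lower Bound, Greedy Scheduling

## I. Introduction

A basic difficulty in packet networks is to keep delays small when each link decides on its own which packet to forward. This paper studies the difficulty in the adversarial queueing model of Borodin *et al.* [1]. An adversary injects packets and chooses their routes, subject only to a limit $r<1$ on the rate at which any link is requested. A protocol is stable if the number of packets in the network remains bounded.

Stability cannot be taken for granted. Andrews *et al.* showed that First-In-First-Out can be unstable [2], and this happens even at arbitrarily low rates [3]. They also proved that four simple protocols are stable on every network: Farthest-to-Go, Nearest-to-Source, Shortest-in-System and Longest-in-System (LIS). Their bounds are exponential in the length $d$ of the longest route. For the first three protocols, they showed that exponential queues do occur. For LIS, they left open whether queues and delays are polynomial in the size of the network.

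Later work narrowed the question. Andrews and Zhang proved that the delay of LIS can be exponential in $d$ [4]. This is the closest earlier result, but their networks are themselves exponentially large in $d$. Adler and Rosén proved that the delay of LIS on an acyclic network is at most linear in the number of nodes [5]. Weinard showed that a broad class of protocols that keep no time information have exponential queues [6], a result that does not cover LIS. Polynomial bounds are attained by more elaborate protocols, both randomized [2] and deterministic [7]. To our knowledge, no lower bound for LIS that is superpolynomial in the network size has been given.

The main contribution of this paper is such a bound. For each fixed $r\in(0,1)$, we show that the worst-case delay of LIS on networks with $m$ edges is $2^{\Theta(m)}$. The lower bound uses networks of bounded degree, routes that repeat no node, and an initially empty system. It involves no ties, so it holds for every tie-breaking rule. We also determine the dependence on the rate: on $n$ nodes, the delay is $r^{-1}(1-r)^{-\Theta(n)}$ once $n\ge 44/r$.

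The traffic that produces these delays is surprisingly mild. For example, it suffices to inject one packet into the *entire network* every three steps. The same construction applies to protocols that follow the order of injection only approximately.

Our construction has a parallel in the analysis of the longest-queue-first (LQF) policy by Li, Boyaci and Xia [8], which builds on that of Dimakis and Walrand [9]. It rests on two observations. First, a set of top priority can be studied on its own, because the schedule restricted to that set is maximal. Second, such a set sustains bad behavior when all its members advance by the same amount. In [8], this is expressed by a *uniformly dominating vector*, which is a service vector plus a multiple of the all-ones vector $e$.

These observations have counterparts here. Under LIS, the older packets form the set of top priority, and they leave runs of occupied time steps on the edges. We route each new packet so that it extends every run in a chosen set by exactly one step. Its vector of crossing times is then a fixed vector plus a multiple of $e$. The distances between the ends of the runs never change, while the runs get longer. A long run can replace many short ones, so logarithmically many edges suffice to hold a packet for a long time, and the others can be reused.

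No theorem of [8] is needed in the proofs. Blocking a packet repeatedly by older packets is also the mechanism of [4]. Our rule for discarding runs resembles the exponential histograms of Datar *et al.* [10].

Section II gives the model. Section III reviews the upper bound. Section IV introduces uniform ladders and computes their timing, and Section V builds an exponentially long ladder on a small network. Section VI gives numerical examples, and Section VII concludes.

## II. Preliminaries

A network is a finite directed graph with $n$ nodes and $m$ edges. Time is divided into steps $0,1,2,\ldots$, and the network is initially empty. Each packet is injected with a route, which is a directed path that repeats no node. Each edge transmits at most one packet per step.

A packet injected at step $s$ is *ready* for its first edge at step $s$. A packet that crosses an edge at step $t$ is ready for its next edge at step $t+1$. It leaves the network after crossing its last edge. If that crossing occurs at step $t$, the *delay* of the packet is $t-s+1$. The *queue* of an edge consists of the packets that are ready for it and have not yet crossed it.

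**Definition 1.** Let $0<r<1$ and $b\ge1$. An injection pattern is an *$(r,b)$-pattern* if, for every edge and every interval of $t$ steps, at most $rt+b$ packets injected during the interval have that edge on their routes.

A protocol is *greedy* if every edge with a non-empty queue transmits a packet. LIS is the greedy protocol that transmits a packet with the earliest injection step. One packet is *older* than another if it was injected at an earlier step.

**Lemma 1.** *Suppose the injection steps are distinct. Under LIS, a packet that becomes ready for an edge at step $t$ crosses it at the first step $t'\ge t$ in which no older packet crosses that edge.*

*Proof.* The packet cannot cross in a step used by an older packet. If it is in the queue during a step in which no older packet crosses, then no older packet is in the queue. It is therefore the oldest packet there and is transmitted. ∎

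**Remark.** Lemma 1 is the only property of LIS used in the lower bound. It plays the role of the maximality property of LQF in [8], and it lets us compute an execution one packet at a time, in order of age.

## III. Upper Bound on Delay under LIS

We first review the exponential upper bound of [2]. A short proof is included to fix the constants under our conventions.

**Theorem 2.** *If all routes of an $(r,b)$-pattern have at most $d$ edges, then every delay under LIS is at most $(b/r)\big((1-r)^{-d}-1\big)$.*

*Proof.* Consider the finitely many packets injected up to some fixed step. Later packets never delay them. Let $D$ be their largest delay, attained by a packet injected at step $s$ with route $\ell_1,\ldots,\ell_N$. Suppose this packet becomes ready for $\ell_i$ at step $s+x_i$. Then $x_1=0$, and we put $x_{N+1}=D$.

In each of the steps $s+x_i,\ldots,s+x_{i+1}-1$, the edge $\ell_i$ transmits a different packet injected no later than $s$. Each of these has delay at most $D$, so it was injected no earlier than $s+x_i+1-D$. Definition 1 gives
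$$x_{i+1}-x_i\le r(D-x_i)+b .$$
With $y_i=D-x_i+b/r$, this reads $y_{i+1}\ge(1-r)y_i$. Hence $b/r\ge(1-r)^N(D+b/r)$. ∎

**Remark.** For this bound to be nearly tight, a packet must meet a succession of busy periods whose lengths decrease geometrically. The packets forming those busy periods must have been delayed in the same way. The difficulty is to sustain this on a small set of edges.

## IV. Uniform Ladders under LIS

In this section, we describe a class of injection patterns for which all crossing times are given by one formula.

### A. Relay Networks

**Definition 2.** A *relay network* consists of stations. A station $u$ has two nodes, $u_{\rm in}$ and $u_{\rm out}$, and a *service edge* from $u_{\rm in}$ to $u_{\rm out}$. Every other edge is a *connecting edge* from $u_{\rm out}$ to $v_{\rm in}$, for two different stations $u$ and $v$.

All our routes begin and end with a service edge. Such a route is specified by a sequence of distinct stations.

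**Lemma 3.** *Under a greedy protocol, at most one packet is present at a node $u_{\rm out}$ in any step, and no packet waits for a connecting edge. Thus, a packet that crosses a service edge at step $t$ is ready for its next service edge, if there is one, at step $t+2$.*

*Proof.* No packet is injected at $u_{\rm out}$, and at most one arrives there per step. By induction on time, each arriving packet finds the node empty and leaves in the following step. ∎

### B. Motivating Examples

**Example 1:** Suppose we have as many stations as we wish, numbered $0,1,2,\ldots$, with all connecting edges present. Inject packet $p$ at step $3p$ and send it through stations $p,p+1,\ldots,2p$. It crosses the service edge of station $z$ at step $2z+p$. For a fixed $z$, these steps are distinct, so no packet waits. The delay of packet $p$ is $2p+1$, which is just the length of its route.

The useful feature of this pattern is that successive packets occupy *consecutive* steps at each station.

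**Example 2:** Keep packets $0,\ldots,11$ as in Example 1. Let packet $12$, injected at step $36$, skip five of its thirteen stations. Lemmas 1 and 3 give the following schedule.

| Station $z$ | 13 | 16 | 18 | 20 | 21 | 22 | 23 | 24 |
|---|---|---|---|---|---|---|---|---|
| Ready at step | 36 | 40 | 46 | 50 | 54 | 56 | 58 | 60 |
| Steps used by older packets | 33–37 | 40–43 | 45–47 | 50–51 | 53 | 55 | none | none |
| Crosses at step | 38 | 44 | 48 | 52 | 54 | 56 | 58 | 60 |

The packet still crosses station $z$ at step $2z+12$. Whenever it takes a shortcut, it arrives inside a run of occupied steps and waits until the run ends. It has the same delay as before and extends each run that it visits by one step.

### C. Definition and Timing of a Uniform Ladder

To reuse stations, we separate a station from the role that it currently plays. We call such a role a *mark*. A mark $x$ has an integer *position* $z(x)$ and a station $\pi(x)$. Several marks may have the same station.

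Consider packets $p=0,\ldots,P$ and integers $0\le a_0\le\cdots\le a_P$. Packet $p$ is injected at step
$$s_p=p+2a_p. \tag{1}$$
These steps are strictly increasing. The packet is given a finite non-empty set $S_p$ of marks with distinct positions, all at least $a_p$. It visits their stations in increasing order of position.

For $x\in S_p$, let $\beta(x)$ be the first packet whose set contains $x$. Let $z^-$ be the position of the mark preceding $x$ in $S_p$, or $a_p-1$ if $x$ is the first mark. The *gap* before $x$ is
$$g_p(x)=z(x)-z^--1\ \ge 0 .$$

**Definition 3.** These data form a *uniform ladder* if the following conditions hold.

- **(L1)** If $x\in S_p$, then $x\in S_{p'}$ for all $p'$ with $\beta(x)\le p'\le p$.
- **(L2)** Different marks with the same station have different positions. If $\pi(x)=\pi(x')$, $z(x)<z(x')$, $x\in S_p$ and $x'\in S_{p'}$, then $p<p'$.
- **(L3)** For every $x\in S_p$, we have $2g_p(x)\le p-\beta(x)$.
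- **(L4)** There is a connecting edge from the station of each mark of $S_p$ to the station of the next.

By (L2), the marks of $S_p$ have distinct stations. With (L4), this shows that every route is a path that repeats no node.

**Theorem 4.** *In a uniform ladder under LIS, packet $p$ crosses the service edge of $\pi(x)$ at step $2z(x)+p$, for every $x\in S_p$.*

*Proof.* We use induction on $p$ and, for a fixed $p$, induction along the route. Let $x\in S_p$, and write $z=z(x)$, $\beta=\beta(x)$ and $g=g_p(x)$.

The packet is ready for the service edge of $\pi(x)$ at step
$$2(z^-+1)+p=2z+p-2g .$$
This follows from (1) if $x$ is the first mark. Otherwise, it follows from Lemma 3 and the induction hypothesis. By (L3), the step lies in $[2z+\beta,\ 2z+p]$.

Now consider the older packets that use this edge. By (L1), those that use it for the mark $x$ are $\beta,\ldots,p-1$. They occupy exactly the steps $2z+\beta,\ldots,2z+p-1$.

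Suppose an older packet $p'$ uses the edge for another mark $x'$. Since $p'<p$, condition (L2) forces $z(x')<z$. Applying (L2) to the packets $p'$ and $\beta$ then gives $p'<\beta$. So $p'$ crosses at step $2z(x')+p'<2z+\beta$.

Thus, from the step at which packet $p$ is ready, the first step not used by an older packet is $2z+p$. Lemma 1 completes the proof. ∎

**Remark.** Restricted to $S_p$, the vector of crossing times is $2z+pe$. This is the counterpart of a uniformly dominating vector. All runs advance equally, so a shortcut that lands inside a run for one packet does so for the next packet as well.

## V. Exponential Delay under LIS

We now construct a uniform ladder whose delay is exponential in the number of stations.

### A. Parameters, Marks and the Network

Fix $r\in(0,1)$ and an integer $k\ge2$. Put
$$\eta=\frac{1-r}{r},\qquad B=\Big\lceil\frac1{1-r}\Big\rceil\ge2,\qquad C=\lceil4\eta B\rceil+6,\qquad a_p=\Big\lceil\frac{\eta p}{2}\Big\rceil .$$
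Let $P$ be the largest integer with $a_P<(C-1)B^{k-1}$. We inject packets $0,\ldots,P$ at the steps (1). The next lemma is proved in the Appendix.

**Lemma 5.** *The following hold.*

1. $4\eta+10\le C\le 11/r$.
2. $2a_P\ge(C-1)B^{k-1}$.
3. *At most $rt+2$ packets are injected into the whole network in any interval of $t$ steps.*

Packet $p$ will use positions between $a_p$ and $2a_p$. We call $2a_p-z$ the *depth* of position $z$ for packet $p$. A deep mark has been used by many packets and can absorb a large gap. We therefore arrange the marks in $k$ levels, with higher levels sparser and deeper.

For $0\le j\le k-1$, define sets of positions by
$$Z_0=\{z\in\mathbb Z: z\not\equiv1 \pmod B\},\qquad Z_j=\{z\in\mathbb Z: z\equiv j \pmod{B^j}\}\quad(j\ge1).$$
Define depth limits by
$$L_0=L_1=0,\qquad L_j=CB^{j-2}\quad(j\ge2),\qquad U_j=CB^j\quad(j\ge0).$$
The sets $Z_0$ and $Z_1$ partition the integers. For $j\ge2$, if $z\in Z_j$, then $z-1\in Z_{j-1}$. This allows a new mark to start its run directly after a mark of the previous level.

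**Definition 4.** A mark of *level* $j$ is a pair $(j,z)$ with $z\in Z_j$. Its position is $z$. It is *in range* for packet $p$ if
$$L_j\le 2a_p-z<U_j .$$
The set $S_p$ consists of the marks that are in range for $p$ and have position at least $a_p$.

**Definition 5.** The relay network $G_{r,k}$ has stations $(j,c)$, for $0\le j<k$ and $0\le c<C$. It has a connecting edge from $(j,c)$ to every other station $(j',c')$ with $|j-j'|\le2$. The station of the mark $(j,z)$ is
$$\pi(j,z)=\big(j,\ \lfloor z/B^j\rfloor \bmod C\big).$$

The network has $2kC$ nodes and at most $6kC^2$ edges. Every in-degree and out-degree is at most $5C$.

### B. Verification of the Ladder Conditions

**Lemma 6.** *The marks of $S_p$ have distinct positions, the largest of which is $2a_p$. Conditions (L1) and (L2) hold. If $x=(j,z)$ belongs to some $S_p$, then*
$$\beta(x)=\min\{p'\ge0:\ 2a_{p'}\ge z+L_j\}. \tag{2}$$

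*Proof.* Levels that differ by at least two have disjoint depth ranges, since $U_j=L_{j+2}$. Adjacent levels have disjoint sets of positions. For levels $0$ and $1$, this holds by definition. For levels $j\ge1$ and $j+1$, it holds because $j\not\equiv j+1\pmod{B^j}$. Hence, the positions in $S_p$ are distinct.

The position $2a_p$ has depth zero and belongs to $Z_0$ or $Z_1$, so it occurs in $S_p$. No larger position is in range.

Let $x=(j,z)\in S_p$. Since $a_{p'}$ is non-decreasing, the conditions $z\ge a_{p'}$ and $2a_{p'}-z<U_j$ hold for every $p'\le p$. The remaining condition, $2a_{p'}\ge z+L_j$, holds from some packet onward. This proves (L1) and (2).

Finally, two different marks with the same station have the form $(j,z)$ and $(j,z')$, where $z'-z$ is a non-zero multiple of $CB^j=U_j$. Suppose $z<z'$, $(j,z)\in S_p$ and $(j,z')\in S_{p'}$. Then
$$2a_p<z+U_j\le z'\le2a_{p'},$$
so $p<p'$. This proves (L2). ∎

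**Lemma 7.** *Conditions (L3) and (L4) hold.*

*Proof.* Let $x=(j,z)\in S_p$. Write $h=2a_p-z$ for its depth and $g=g_p(x)$ for its gap. We will use the following observation:
$$\text{if a mark in range for $p$ has position } w<z,\text{ then } g\le z-w-1. \tag{3}$$
Indeed, either that mark belongs to $S_p$, or $w\le a_p-1$. In both cases, $z^-\ge w$.

Let $i\ge0$ be the least integer with $h<(C-1)B^i$. Since $h\le a_p<(C-1)B^{k-1}$, we have $i\le k-1$.

First, suppose $i=0$. The position $z-1$ has depth $h+1<C$ and belongs to $Z_0$ or $Z_1$. The corresponding mark is in range, so $g=0$ by (3), and (L3) holds. The mark $x$ and its predecessor, if there is one, both have depth less than $C=L_2$. Their levels are thus $0$ or $1$, and (L4) holds for this pair.

Now suppose $i\ge1$, so that $(C-1)B^{i-1}\le h<(C-1)B^i$. Every depth $h'\in[h,\ h+B^i]$ satisfies
$$CB^{i-2}\le h'<CB^i .$$
Consequently, every mark of level $i$ at such a depth is in range. Moreover, every mark in range at such a depth has level $i-1$, $i$ or $i+1$.

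The interval $[z-B^i,\ z-1]$ contains a position of $Z_i$. By (3),
$$g\le B^i-1 .$$
The predecessor of $x$, if there is one, has depth $h+g+1\le h+B^i$. Its level and the level $j$ of $x$ both belong to $\{i-1,i,i+1\}$. Their stations are different by (L2), so the required connecting edge exists. This proves (L4).

It remains to prove (L3) when $i\ge1$. If $j=i+1$, then $z-1\in Z_i$, and the mark $(i,z-1)$ is in range. So $g=0$ by (3).

If $j\le i$, then $L_j\le CB^{i-2}\le (C/2)B^{i-1}$. Since $C\ge4\eta B+6$,
$$h-L_j\ \ge\ (C/2-1)B^{i-1}\ \ge\ (2\eta B+2)B^{i-1}\ \ge\ 2\eta g+2 .$$
Put $p'=p-2g$. Using $\eta p>2a_p-2$, we obtain
$$\eta p'>2a_p-2-2\eta g=z+h-2-2\eta g\ \ge\ z+L_j\ \ge\ 0 .$$
Hence $p'>0$ and $2a_{p'}\ge\eta p'>z+L_j$. By (2), $\beta(x)\le p-2g$, which is (L3). ∎

### C. Delay and Queue Size under LIS

**Theorem 8.** *For every $r\in(0,1)$ and $k\ge2$, there is an $(r,2)$-pattern on $G_{r,k}$ for which, under LIS,*

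1. *some packet has delay greater than $(C-1)B^{k-1}$, and*
2. *some queue contains at least $B^{k-1}/(kC)$ packets.*

*Proof.* The pattern constructed above is an $(r,2)$-pattern by Lemma 5. It is a uniform ladder by Lemmas 6 and 7. By Theorem 4, packet $p$ crosses its last edge at step $4a_p+p$, so its delay is exactly
$$(4a_p+p)-s_p+1=2a_p+1. \tag{4}$$
Taking $p=P$ and using Lemma 5 proves the first statement.

For the second, let $u$ be an integer with $0\le u\le2B^{k-1}$. By Lemma 5,
$$\eta P>2a_P-2\ge(4\eta+9)B^{k-1}-2\ge(2\eta+1)u+2 .$$
In particular, $P>u$. Packet $p=P-u$ crosses its last edge at step
$$4a_p+p\ \ge\ (2\eta+1)(P-u)\ >\ (\eta+1)P+2\ >\ s_P .$$
Thus, more than $2B^{k-1}$ packets are present at step $s_P$, and they are distributed over $2kC$ nodes. All packets at one node belong to one queue, because an in-node has a single outgoing edge and an out-node holds at most one packet. The second statement follows. ∎

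Let $D(n,r)$ be the largest delay under LIS over all networks with at most $n$ nodes and all $(r,2)$-patterns.

**Corollary 9.** *For every $r\in(0,1)$ and $n\ge44/r$,*
$$\frac4r\,(1-r)^{-n/132}\ \le\ D(n,r)\ \le\ \frac2r\,(1-r)^{-n}.$$
*For fixed $r$, the worst-case delay and queue size over networks with at most $m$ edges are both $2^{\Theta(m)}$. The lower bounds hold on networks of bounded degree.*

*Proof.* The upper bound on $D(n,r)$ follows from Theorem 2.

For the lower bound, take $k=\lfloor rn/22\rfloor\ge2$. By Lemma 5, $G_{r,k}$ has at most $n$ nodes, and $C-1\ge4/r$. Also, $k-1\ge rn/66$. Theorem 8 gives $D(n,r)\ge(4/r)B^{rn/66}$.

It suffices to show that $B^r\ge(1-r)^{-1/2}$. For $r\ge1/2$, this follows from $B\ge1/(1-r)$. For $r\le1/2$, we have $B=2$, and the concave function $2r\ln2+\ln(1-r)$ vanishes at both $0$ and $1/2$.

For the statement about edges, take $k=\lfloor m/(6C^2)\rfloor$ in Theorem 8, with $m$ large. The upper bounds follow from Theorem 2 with $d\le m$, since a queue holds at most $rD+2$ packets when all delays are at most $D$. ∎

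**Remark.** Corollary 9 and Theorem 2 identify the rates at which LIS remains efficient. If $r$ depends on $n$, then $rD(n,r)$ is polynomially bounded in $n$ if and only if $r=O((\log n)/n)$.

### D. Further Properties of the Construction

Suppose $r=1/q$ for an odd integer $q\ge3$. Then $\eta=q-1$ is even, and
$$B=2,\qquad C=8q-2,\qquad s_p=qp .$$
The injections are exactly periodic. The pattern therefore also obeys the window constraint of [2], with window $q$ and rate $1/q$. Because the injection steps are well separated, the lower bound extends beyond LIS.

**Definition 6.** A greedy protocol is *$\Delta$-age-respecting* if an edge never transmits a packet while its queue contains another packet injected at least $\Delta$ steps earlier.

An example is any earliest-deadline rule in which the deadline at each edge is the injection step plus an offset in $[0,\Delta)$. The offsets may be random and may depend on the route.

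**Corollary 10.** *Let $q\ge3$ be odd and let $n\ge32q$. There are a network with at most $n$ nodes and a pattern that injects one packet every $q$ steps, on which every $\Delta$-age-respecting protocol with $\Delta\le q$ has delay at least $2^{\lfloor n/(16q)\rfloor}$.*

*Proof.* Use $G_{1/q,k}$ with $k=\lfloor n/(16q)\rfloor$. Any two injection steps differ by at least $q$. The protocol must therefore transmit the oldest packet in each queue, and its execution is that of LIS. Apply Theorem 8. ∎

**Remark.** Fix a rate $r$. Suppose a protocol is $\Delta(n)$-age-respecting on networks with at most $n$ nodes and has polynomial delay for all $(r,1)$-patterns. Apply Corollary 10 with the least odd $q\ge\max\{3,\Delta(n),1/r\}$. It follows that $\Delta(n)=\Omega(n/\log n)$.

## VI. Numerical Examples

The values in this section are computed from (4). Take $r=1/3$, so that $B=2$, $C=22$ and $a_p=p$. The network $G_{1/3,k}$ has $44k$ nodes, and packet $p$ is injected at step $3p$. The last packet is $P=21\cdot2^{k-1}-1$, and its delay is $21\cdot2^k-1$.

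| $k$ | Nodes | Delay of the last packet |
|---|---|---|
| 10 | 440 | 21,503 |
| 20 | 880 | 22,020,095 |
| 30 | 1,320 | 22,548,578,303 |

Each packet has the same injection step and the same delay as in Example 1. There, the last packet visits $P+1$ stations. Here, the whole network has only $22k$.

The large delay is also typical of the pattern. By (4), the average delay over all packets is $P+1=21\cdot2^{k-1}$.

## VII. Conclusion

We have shown that LIS does not guarantee polynomial delay or polynomial queue size. At every fixed rate, its worst case is exponential in the number of edges, even on networks of bounded degree with traffic that is almost perfectly regular. The upper bound of [2] is tight up to a constant factor in the exponent, and the linear bound for acyclic networks [5] does not extend to networks with cycles.

In the proof, crossing times advance uniformly, as the longest queues do in [8]. Equal advance keeps the runs of occupied steps aligned, so that most of them can be abandoned and their edges reused. We have not determined the best constant in the exponent. Our adversary also changes its routes over time, so the result does not address traffic confined to a fixed, polynomial-size set of routes.

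## Appendix

*Proof of Lemma 5.* From $1/(1-r)\le B<1/(1-r)+1$, we get
$$\eta+1=\frac1r\le\eta B<\frac2r-1 .$$
Hence $4\eta+10\le C<8/r+3<11/r$, which is the first statement.

By the choice of $P$, we have $a_{P+1}\ge(C-1)B^{k-1}$. Also,
$$a_{P+1}-a_P\le\lceil\eta/2\rceil\le(C-1)/2 .$$
Therefore $2a_P\ge2(C-1)B^{k-1}-(C-1)\ge(C-1)B^{k-1}$, which is the second statement.

Finally, (1) gives $p/r\le s_p<p/r+2$. If $s_p\in[t_0,\ t_0+t-1]$, then $p/r\in(t_0-2,\ t_0+t-1]$. So $p$ lies in a half-open interval of length $r(t+1)$. Such an interval contains at most $\lceil r(t+1)\rceil<rt+2$ integers. ∎

## References

[1] A. Borodin, J. Kleinberg, P. Raghavan, M. Sudan and D. P. Williamson, "Adversarial queuing theory," *Journal of the ACM*, vol. 48, no. 1, 2001.

[2] M. Andrews, B. Awerbuch, A. Fernández, T. Leighton, Z. Liu and J. Kleinberg, "Universal-stability results and performance bounds for greedy contention-resolution protocols," *Journal of the ACM*, vol. 48, no. 1, 2001. Preliminary version in *Proc. FOCS*, 1996.

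[3] R. Bhattacharjee, A. Goel and Z. Lotker, "Instability of FIFO at arbitrarily low rates in the adversarial queueing model," *SIAM Journal on Computing*, vol. 34, no. 2, 2005.

[4] M. Andrews and L. Zhang, "The effects of temporary sessions on network performance," *SIAM Journal on Computing*, vol. 33, no. 3, 2004.

[5] M. Adler and A. Rosén, "Tight bounds for the performance of Longest In System on DAGs," *Journal of Algorithms*, vol. 55, no. 2, 2005.

[6] M. Weinard, "The necessity of timekeeping in adversarial queueing," in *Proc. Workshop on Experimental and Efficient Algorithms*, 2005.

[7] M. Andrews, A. Fernández, A. Goel and L. Zhang, "Source routing and scheduling in packet networks," *Journal of the ACM*, vol. 52, no. 4, 2005.

[8] B. Li, C. Boyaci and Y. Xia, "Performance guarantee under longest-queue-first schedule in wireless networks," arXiv:1107.3199, 2011.

[9] A. Dimakis and J. Walrand, "Sufficient conditions for stability of longest-queue-first scheduling: second-order properties using fluid limits," *Advances in Applied Probability*, vol. 38, no. 2, 2006.

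[10] M. Datar, A. Gionis, P. Indyk and R. Motwani, "Maintaining stream statistics over sliding windows," *SIAM Journal on Computing*, vol. 31, no. 6, 2002.
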